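\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\iI}{\mathcal{I}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\tC}{\widetilde{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
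\DeclareMathOperator{\GL}{GL}

\title[The Canonical Ring of the Commuting Variety]{The Canonical Ring of the Commuting Variety and the Equations of Its Link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Knutson showed that the variety of pairs of commuting $n\times n$ matrices is a component of a reduced complete intersection, the scheme of pairs with diagonal commutator. Knutson and Hreinsd\'ottir proposed that the residual part is cut out by determinants whose columns are diagonals of polynomials in the two matrices. By linkage, this is a question about the generators of the canonical module of the commuting variety.

In this paper, we prove that these determinants complete the equations for every $n$, over the complex numbers. More generally, we show that the canonical ring of the commuting variety is generated in degree one by alternating polynomials, and that the minimal numbers of generators of its graded pieces are the Fuss--Catalan numbers. The corresponding canonical model is a small Gorenstein modification, which we identify with the graph of the natural rational map to the Hilbert scheme of points of the plane.
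\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A pair of commuting $n\times n$ matrices is a module of length $n$ over the polynomial ring in two variables, together with a basis. For this reason the commuting variety
\[
C=\{(X,Y)\in \mathfrak{gl}_n\times\mathfrak{gl}_n \ \vert\ XY=YX\}_{\mathrm{red}}
\]
is the local model for moduli of zero-dimensional sheaves on a surface. It is irreducible of dimension $n^2+n$ by Motzkin--Taussky \cite{MT} and Gerstenhaber \cite{Ger}. Its canonical divisor fails to be $\mathbb{Q}$-Cartier already for $n=2$.

In order to study $C$ by linkage, Knutson \cite{Knu} introduced the diagonal commutator scheme $D$, defined by the off-diagonal entries of $XY-YX$. He proved that $D$ is a reduced complete intersection having $C$ as a component. The union $D'$ of the remaining components was shown to be irreducible by Young \cite{You}. The ideal of $D'$ in $D$ is isomorphic to the canonical module $\omega_C$.

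Knutson found equations for $D'$ in the form of determinants whose columns are the diagonals of powers of $X$ and $Y$, and raised the problem of whether such determinants define $D'$ in $D$. Guided by computer calculations for matrices of small size, Hreinsd\'ottir \cite{Hre} conjectured generators of the same shape, in which mixed expressions such as $XY+YX$ also occur.

The closest general result is due to Ginzburg \cite{Gin}. He proved that the normalization of the isospectral commuting variety, which parameterizes commuting pairs with an ordering of their joint eigenvalues, is Gorenstein with trivial canonical sheaf. This describes $\omega_C$ through functions on a normalization, but it does not provide generators.

The purpose of this paper is to find generators for $\omega_C$ and for all of its reflexive powers $\omega_C^{[k]}$, and thereby to determine the ideal of $D'$.

\medskip

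Let $A\subset \bC[x_1,y_1,\dots,x_n,y_n]$ be the space of polynomials which alternate under permutations of the points $(x_i,y_i)$. These are the sections of the tautological line bundle $\oO(1)$ on the Hilbert scheme $H_n$ of $n$ points of the plane. Let $\tC\subset C\times H_n$ be the closure of the graph of the rational map which sends a commuting pair to its joint spectrum.

We prove (Theorem~\ref{model}) that $\tC$ is normal and Gorenstein with canonical bundle $\oO(1)$ and that $\tC\to C$ is an isomorphism in codimension one. We then show (Theorem~\ref{ring}) that
\[
\omega_C^{[k]}=\oO(C)\cdot A^k \qquad\text{for all } k\ge 1.
\]
In particular, the canonical ring $\bigoplus_{k\geq 0}\omega_C^{[k]}$ is generated in degree one. The minimal generators of $\omega_C^{[k]}$ are counted by the higher $q,t$-Catalan polynomial of Garsia--Haiman \cite{GH}, and their number is
\[
\frac{1}{kn+1}\binom{(k+1)n}{n}.
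\]

The case $k=1$ solves the problem of Knutson and Hreinsd\'ottir. We prove (Theorem~\ref{link}) that the ideal of $D'$ is generated by the off-diagonal entries of $XY-YX$ together with the determinants
\[
\det\big(\operatorname{diag} w_1(X,Y),\dots,\operatorname{diag} w_n(X,Y)\big),
\]
where the $w_j$ are symmetrized monomials. The number of determinants needed is the $n$-th Catalan number. We also obtain the last module in the minimal free resolution of $\oO(C)$ and the regularity of $\oO(C)$ (Corollary~\ref{betti}).

\medskip

Our proofs rest on Haiman's $n!$ theorem \cite{Hai01} and vanishing theorem \cite{Hai02}. To a symmetric subscheme $W\subset S\times\bA^{2m}$ we attach the scheme of fibers of the isospectral Hilbert scheme contained in $W$. This is a version of the $G$-Hilbert scheme of Ito--Nakamura \cite{IN}. Under a dimension hypothesis, its structure sheaf is a direct summand of the only homology sheaf of a Koszul complex, and this controls both its depth and its cohomology.

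We use this construction twice. The first use is auxiliary. It shows that the isospectral commuting variety is Cohen--Macaulay before normalization, as predicted by Haiman \cite{Hai01}. Since this is more than \cite{Gin} provides, we include a full proof. The second use produces $\tC$ and computes its pluricanonical forms. Throughout we work with the reduced variety $C$. We neither use nor discuss the reducedness of the scheme defined by $XY=YX$ (cf.\ \cite{Jel}).

\subsection*{Layout of the paper} In \S\ref{background} we recall Haiman's theorems and record some elementary facts on commuting matrices. Cluster schemes are introduced in \S\ref{clusters}, and \S\ref{isospectral} realizes the isospectral commuting variety as an open subset of one of them. The canonical model and the canonical ring are the subject of \S\ref{canonical}. In \S\ref{applications} we deduce the equations of $D'$ and the statements on syzygies.

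\subsection*{Notation and conventions} All schemes are of finite type over $\bC$. We fix $n\ge2$ and put $V=\bC^n$, $\fg=\mathfrak{gl}_n$ and $P=\bC[x,y]$. The polynomials of degree less than $d$ form the subspace $P_{<d}$.

The symmetric group $\fS_m$ permutes the points of $\bA^{2m}=(\bA^2)^m=\Spec R_m$, where $R_m=\bC[x_1,y_1,\dots,x_m,y_m]$. We identify the space $A_m\subset R_m$ of alternating polynomials with $\wedge^mP$ by
\[
f_1\wedge\dots\wedge f_m\longmapsto\det\big(f_j(x_i,y_i)\big).
\]
The span of the $k$-fold products of elements of $A_m$ is denoted by $A_m^k$. We write $A=A_n$.

\section{Hilbert Schemes, Procesi Bundles and Commuting Matrices}\label{background}

This section contains the results from the literature on which our arguments rely, followed by two simple lemmas on cyclic pairs of matrices.

\subsection{The isospectral Hilbert scheme}
The Hilbert scheme $H_m$ of ideals $I\subset P$ of colength $m$ is smooth and irreducible of dimension $2m$. It carries the tautological bundle $\bB$ with fibers $P/I$ and the line bundle $\oO(1)=\det\bB$. We write $[I]$ for the zero-cycle of $P/I$. The Hilbert--Chow morphism $I\mapsto[I]$ to $\bA^{2m}/\fS_m$ is projective and surjective, and $\oO(1)$ is relatively ample. By \cite{Bri}, the ideals of colength $m\ge1$ supported at a given point form a variety of dimension $m-1$.

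\begin{defi} \emph{(Isospectral Hilbert scheme)}
The \emph{isospectral Hilbert scheme} is the reduced subscheme
\[
\hH_m=\Big\{(I,p_1,\dots,p_m)\ \Big\vert\ [I]=\sum_i[p_i]\Big\}\subset H_m\times\bA^{2m}.
\]
The pushforward $\pP$ of its structure sheaf to $H_m$ is the \emph{Procesi sheaf}. The scheme-theoretic fiber over $I$ is denoted by $\hH_m(I)\subset\bA^{2m}$.
\end{defi}

Thus $\pP$ is an $\fS_m$-equivariant quotient algebra of $\oO_{H_m}\otimes R_m$.

The quotient map $P\otimes\oO_{H_m}\to\bB$ turns elements of $A_m=\wedge^mP$ into sections of $\oO(1)$. If $I$ is the ideal of distinct points $p=(p_1,\dots,p_m)$, evaluation at these points trivializes the fiber of $\oO(1)$ at $I$, and the section defined by $a\in A_m$ takes the value $a(p)$. In this way we get inclusions $A_m^k\subset H^0(H_m,\oO(k))$. They are $R_m^{\fS_m}$-linear and compatible with products.

\begin{thm}\label{haiman} \emph{(Haiman \cite{Hai98,Hai01,Hai02})}
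\begin{enumerate}
\item $\pP$ is locally free of rank $m!$ and $\pP^{\fS_m}=\oO_{H_m}$. The map $f\mapsto f(x_1,y_1)$ induces an isomorphism $\bB\cong\pP^{\fS_{m-1}}$, where $\fS_{m-1}$ is the stabilizer of the index $1$.
\item $\pP^\vee\cong\pP(-1)$.
\item $H^i(H_m,\pP(k))=0$ for $i>0$ and $k\ge0$, and $H^0(H_m,\oO(k))=A_m^k$ for $k\ge1$.
\item Let $R_{m,+}^{\fS_m}$ be the ideal of invariants without constant term. For $k\geq 1$, the bigraded Hilbert series of $A_m^k/R_{m,+}^{\fS_m}A_m^k$ is the higher $q,t$-Catalan polynomial $C_m^{(k)}(q,t)$ of \cite{GH}. Its value at $q=t=1$ is $\frac1{km+1}\binom{(k+1)m}{m}$.
\end{enumerate}
\end{thm}

Statements (1) and (2) belong to the $n!$ theorem \cite{Hai01}, by which $\hH_m$ is Gorenstein with dualizing sheaf $\oO(-1)$. Statement (3) follows from the computation of $H^i(H_m,\pP\otimes\bB^{\otimes l})$ in \cite[Theorem~2.1]{Hai02}, because $\oO(k)$ is a direct summand of $\bB^{\otimes km}$. Statement (4) combines \cite{Hai98} with the vanishing theorem on the punctual Hilbert scheme in \cite{Hai02}.

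\subsection{Commuting matrices}
A pair $(X,Y)\in C$ makes $V$ a $P$-module. Its zero-cycle is the \emph{joint spectrum} of the pair.

\begin{defi} \emph{(Isospectral commuting variety)}
We denote by $\hC\subset C\times\bA^{2n}$ the reduced subscheme of triples $(X,Y,p)$ such that $\sum_i[p_i]$ is the joint spectrum of $(X,Y)$.
\end{defi}

The projection $\hC\to C$ is finite and its fibers are $\fS_n$-orbits. The locus where the $p_i$ are distinct is irreducible, since it is swept out by conjugates of diagonal pairs. Its closure is $\fS_n$-stable and maps onto the irreducible variety $C$. Hence $\hC$ is irreducible of dimension $n^2+n$.

By Weyl's theorem, $R_n^{\fS_n}$ is generated by the sums $\sum_ix_i^ay_i^b$, which agree with $\tr(X^aY^b)$ on $\hC$. Taking invariants in the surjection $\oO(C)\otimes R_n\to\oO(\hC)$, we find
\begin{equation}\label{invariants}
\oO(\hC)^{\fS_n}=\oO(C).
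\end{equation}

We call a pair \emph{cyclic} if $V$ is a cyclic $P$-module. The cyclic pairs form an open subset $C^\circ\subset C$, and taking the annihilator of $V$ defines a morphism
\[
h\colon C^\circ\longrightarrow H_n .
\]
The triples $(X,Y,v)$ in which $v$ generates $V$ form an open subset of $C^\circ\times V$ which surjects onto $C^\circ$. This subset is a principal $\GL_n$-bundle over $H_n$ (cf.\ \cite[Theorem~1.9]{Nak}). Therefore both $C^\circ$ and $h$ are smooth.

\begin{lem}\label{omega}
$\omega_{C^\circ}\cong h^*\oO(1)$.
\end{lem}

\begin{proof}
The differential of the commutator at $(X,Y)$ is the map $\fg\oplus\fg\to\fg$ given by $(\xi,\eta)\mapsto[\xi,Y]+[X,\eta]$. Under the trace pairing, its cokernel is dual to $\operatorname{End}_P(V)$. For a cyclic pair this algebra is $P/h(X,Y)$ and has dimension $n$. The kernel then has dimension $n^2+n$, so it is the tangent space of $C^\circ$. We obtain an exact sequence of vector bundles
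\[
0\longrightarrow T_{C^\circ}\longrightarrow(\fg\oplus\fg)\otimes\oO\longrightarrow\fg\otimes\oO\longrightarrow h^*\bB^\vee\longrightarrow0,
\]
and we take determinants.
\end{proof}

\begin{lem}\label{dimension}
Let $F\subset C\times H_n$ be the set of triples $(X,Y,I)$ such that $[I]$ is the joint spectrum of $(X,Y)$. Then $\dim F\le n^2+n$, and the part of $F$ lying over $C-C^\circ$ has dimension at most $n^2+n-2$. In particular, $C-C^\circ$ has codimension at least two in $C$.
\end{lem}

\begin{proof}
We first consider commuting nilpotent pairs of size $r$. Suppose that $X$ has $\ell$ Jordan blocks. The quotient of its centralizer by the radical is a product of matrix algebras whose sizes add up to $\ell$. The nilpotent elements of the centralizer thus form an irreducible subset of codimension $\ell$. Consequently, the nilpotent pairs with $X$ of the given Jordan type form a set of dimension $r^2-\ell$.

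If $\ell=1$, all these pairs are cyclic. If $\ell=2$ and the blocks have sizes $a\ge b$, the module $P/(x^a,x^by,y^2)$ shows that the general pair is cyclic. Hence the nilpotent pairs have dimension $r^2-1$, and the non-cyclic ones have dimension at most $r^2-3$.

Now fix the multiplicities $r_1,\dots,r_s$ of the joint spectrum. A point of $F$ is given by a decomposition of $V$ into subspaces of these dimensions together with, for each $j$, a point of $\bA^2$, a nilpotent pair of size $r_j$ and a punctual ideal of colength $r_j$. The number of parameters is
\[
\Big(n^2-\sum_jr_j^2\Big)+\sum_j\big(2+(r_j^2-1)+(r_j-1)\big)=n^2+n.
\]
If $(X,Y)$ is not cyclic, then one of the nilpotent pairs is not cyclic, and the count drops by at least two. The last assertion holds because $F\to C$ is surjective.
\end{proof}

\section{Cluster Schemes of Symmetric Subschemes}\label{clusters}

In this section, we introduce our main tool and determine its depth and its cohomology. We fix a smooth variety $S$ and an $\fS_m$-stable closed subscheme
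\[
W\subset S\times\bA^{2m}
\]
which is finite over $S$. The group acts trivially on $S$. We write $\iI_W\subset\oO_S\otimes R_m$ for the ideal of $W$.

\subsection{The structure sheaf of a cluster scheme}

\begin{defi} \emph{(Cluster scheme)}
The \emph{cluster scheme} $\Gamma(W)\subset S\times H_m$ is the common zero scheme of the local sections of the vector bundle $\oO_S\boxtimes\pP$ defined by the local sections of $\iI_W$.
\end{defi}

In other words, a morphism $T\to S\times H_m$ factors through $\Gamma(W)$ if and only if
\begin{equation}\label{functor}
T\times_{H_m}\hH_m\subset T\times_SW
\end{equation}
as subschemes of $T\times\bA^{2m}$. The closed points of $\Gamma(W)$ are the pairs $(s,I)$ with $\hH_m(I)\subset W_s$.

The dual bundle $\pP^\vee$ is an equivariant $R_m$-module by $(f\varphi)(g)=\varphi(fg)$. We consider the $\fS_m$-equivariant coherent sheaf
\begin{equation}\label{defM}
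\mM=(\oO_S\boxtimes\pP^\vee)\big/\iI_W\cdot(\oO_S\boxtimes\pP^\vee)=\oO_W\otimes_{R_m}\pP^\vee
\end{equation}
on $S\times H_m$.

\begin{lem}\label{cyclic}
Evaluation at $1\in\pP$ induces an isomorphism $\mM^{\fS_m}\cong\oO_{\Gamma(W)}$.
\end{lem}

\begin{proof}
Since $\pP^{\fS_m}$ is freely generated by $1$, the map $\varphi\mapsto\varphi(1)$ identifies $(\oO_S\boxtimes\pP^\vee)^{\fS_m}$ with $\oO_{S\times H_m}$. Taking invariants is exact. Thus $\mM^{\fS_m}$ is the quotient of $\oO_{S\times H_m}$ by the ideal generated by the averages of the elements $f\varphi$, with $f\in\iI_W$ and $\varphi\in\oO_S\boxtimes\pP^\vee$. The average of $f\varphi$ takes the value $\varphi(f)$ at $1$. These functions generate the ideal of $\Gamma(W)$.
\end{proof}

\subsection{Depth and cohomology}

\begin{prop}\label{tool}
Suppose that $W$ is Cohen--Macaulay of pure dimension $e$ and that
\begin{equation}\label{hypothesis}
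\dim\big(W\times_{\bA^{2m}}\hH_m\big)\le e.
\end{equation}
\begin{enumerate}
\item $\Gamma(W)$ is Cohen--Macaulay of dimension $e$ at each of its closed points.
\item If $S$ is affine and $k\ge1$, then $H^i(\Gamma(W),\oO(k))=0$ for $i>0$ and the restriction map
\[
\oO(S)\otimes A_m^k\longrightarrow H^0(\Gamma(W),\oO(k))
\]
is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
The sheaf $\oO_W\boxtimes\pP^\vee$ is locally free on $W\times H_m$ by Theorem~\ref{haiman}(1). Viewed as a sheaf on the finite cover $W\times\hH_m$, it is therefore Cohen--Macaulay of dimension $e+2m$ at every closed point.

Let $u_1,\dots,u_{2m}$ be the differences of the coordinates of $\bA^{2m}$ on the two factors of $W\times\hH_m$. Their zero scheme is $W\times_{\bA^{2m}}\hH_m$. By \eqref{hypothesis}, they form a regular sequence on $\oO_W\boxtimes\pP^\vee$ at every point of this zero scheme. Pushing their Koszul complex forward by the finite morphism to $S\times H_m$, we obtain an exact sequence
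\begin{equation}\label{koszul}
0\to\wedge^{2m}\bC^{2m}\otimes(\oO_W\boxtimes\pP^\vee)\to\cdots\to\oO_W\boxtimes\pP^\vee\to\mM\to0.
\end{equation}
Moreover, $\mM$ is Cohen--Macaulay of dimension $e$ at every closed point of its support. A nonzero direct summand of a Cohen--Macaulay module over a local ring is Cohen--Macaulay of the same dimension. Now (1) follows from Lemma~\ref{cyclic}.

Suppose that $S$, and hence $W$, is affine. By Theorem~\ref{haiman}(2) and (3), the bundle $\pP^\vee(k)\cong\pP(k-1)$ has no higher cohomology for $k\ge1$. After twisting by $\oO(k)$, the sequence \eqref{koszul} is a finite left resolution of $\mM(k)$ by sheaves without higher cohomology. It follows that $\mM(k)$ has no higher cohomology and that \eqref{koszul} remains exact on global sections. In particular,
\[
H^0(\mM(k))=\oO(W)\otimes_{R_m}H^0(H_m,\pP^\vee(k)).
\]
As $\oO(W)$ is a quotient of $\oO(S)\otimes R_m$, the map
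\[
\oO(S)\otimes H^0(H_m,\pP^\vee(k))\longrightarrow H^0(\mM(k))
\]
induced by \eqref{defM} is surjective. By Lemma~\ref{cyclic}, its invariant part is the restriction map from $\oO(S)\otimes H^0(H_m,\oO(k))=\oO(S)\otimes A_m^k$ to $H^0(\Gamma(W),\oO(k))$. This proves (2).
\end{proof}

\section{The Isospectral Commuting Variety as a Cluster Scheme}\label{isospectral}

We wish to apply Proposition~\ref{tool} to $W=\hC$, and for this we must know that $\hC$ is Cohen--Macaulay. In this section, we deduce that from Proposition~\ref{tool} itself, by placing $C$ in a product of two Hilbert schemes. We set
\[
m=\binom n2,\qquad\text{so that}\qquad m+n=\binom{n+1}2 .
\]

\subsection{Commuting matrices as nested ideals}
For $d\ge1$, let $U_d\subset H_{d(d+1)/2}$ be the open set of ideals $I$ with $P=P_{<d}\oplus I$. It contains the ideal $(x,y)^d$. Let
\[
N=\{(I,I')\ \vert\ I'\subset I\}\subset U_{n-1}\times U_n
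\]
with its reduced structure.

\begin{lem}\label{nested}
There is an isomorphism $N\cong C$ under which the $P$-module $I/I'$ is isomorphic to $V$.
\end{lem}

\begin{proof}
Let $(I,I')\in N$. The space $I\cap P_{<n}$ has a unique basis of the form
\[
f_i\in x^{n-i}y^{i-1}+P_{<n-1},\qquad1\le i\le n.
\]
From $P=P_{<n}\oplus I'$ we get $I=(I\cap P_{<n})\oplus I'$, so the $f_i$ give a basis of $I/I'$. The matrices of $x$ and $y$ in this basis define a morphism $\alpha\colon N\to C$.

Conversely, let $(X,Y)\in C$ and let $M$ be the $n\times(n-1)$ matrix over $P$ with columns
\begin{equation}\label{columns}
(y-Y)e_i-(x-X)e_{i+1},\qquad1\le i\le n-1,
\end{equation}
where $e_1,\dots,e_n$ is the standard basis. Its signed maximal minors form a row vector $g=(g_1,\dots,g_n)$ with $gM=0$. We choose the overall sign so that $g_i$ has leading form $x^{n-i}y^{i-1}$. Filter the complex
\begin{equation}\label{HB}
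0\longrightarrow P^{\oplus(n-1)}\xrightarrow{\ M\ }P^{\oplus n}\xrightarrow{\ g\ }P
\end{equation}
by degree, placing the generators of its terms in degrees $n$, $n-1$ and $0$. The associated graded complex is the Hilbert--Burch resolution of $P/(x,y)^{n-1}$. Hence \eqref{HB} is exact and the ideal $I=(g_1,\dots,g_n)$ lies in $U_{n-1}$.

The $P$-linear map $P^{\oplus n}\to V$ given by $e_i\mapsto e_i$ kills the columns \eqref{columns}. It therefore induces a surjection $I\to V$. Its kernel $I'$ is a complement in $I$ to the span of the $g_i$, so $I'\in U_n$. The same construction works with coefficients in $\oO(C)$. It thus defines a morphism $\beta\colon C\to N$, and $\alpha\circ\beta$ is the identity.

Finally, let $(I,I')\in N$ and $(X,Y)=\alpha(I,I')$. The polynomial $yf_i-xf_{i+1}$ lies in $I\cap P_{<n}$, and its class in $I/I'$ has coordinate vector $Ye_i-Xe_{i+1}$. This says that $fM=0$ for $f=(f_1,\dots,f_n)$. Since $M$ has rank $n-1$ and the $g_i$ have no common factor, $f$ is a polynomial multiple of $g$. Comparing leading forms gives $f=g$. The ideals $(g_1,\dots,g_n)\subset I$ have the same colength, so they are equal. The map $I\to V$ constructed above is then the projection onto $I/I'$. Thus $\beta\circ\alpha$ is the identity on closed points, which suffices because $N$ is reduced.
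\end{proof}

\subsection{Separating the last $n$ points}

\begin{prop}\label{CM}
The variety $\hC$ is Cohen--Macaulay. Consequently, $C$ is Cohen--Macaulay and normal.
\end{prop}

\begin{proof}
Let $S=H_{m+n}\times\bA^{2n}$ and consider
\[
W=\hH_{m+n}\subset S\times\bA^{2m},
\]
where $\bA^{2m}$ records the first $m$ points and $\bA^{2n}$ records the last $n$. By Theorem~\ref{haiman}(1), $W$ is Cohen--Macaulay of pure dimension $e=2(m+n)$.

We check \eqref{hypothesis}. The fiber product in question is finite over the set of pairs $(I,I')\in H_m\times H_{m+n}$ with $[I]\le[I']$. Consider a point of the plane at which these cycles have multiplicities $a\le b$, with $b\ge1$. It contributes
\[
2+(b-1)+\max(a-1,0)\le2b
\]
parameters. The sum over all such points is at most $e$. By Proposition~\ref{tool}, the scheme
\[
\Gamma=\Gamma(W)\subset H_{m+n}\times\bA^{2n}\times H_m
\]
is Cohen--Macaulay.

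Let $(I',p,I)$ be a closed point of $\Gamma$, so that $\hH_m(I)\times\{p\}\subset\hH_{m+n}(I')$. By Theorem~\ref{haiman}(1), a polynomial $f\in P$ lies in $I'$ exactly when $f(x_1,y_1)$ vanishes on $\hH_{m+n}(I')$, and likewise for $I$. Hence $I'\subset I$.

Restricting the elements of $R_{m+n}^{\fS_{m+n}}$ along the inclusion \eqref{functor}, we also see that $\Gamma$ is a closed subscheme of the fiber product
\[
\Phi=H_{m+n}\times_{\bA^{2(m+n)}/\fS_{m+n}}(\bA^{2n}\times H_m),
\]
whose points satisfy $[I']=[I]+\sum_i[p_i]$. Let $\Phi^\circ\subset\Phi$ be the open subscheme where $P/I'$ is reduced. It is isomorphic to a dense open subset of $\bA^{2n}\times H_m$, and each of its closed points lies in $\Gamma$. Therefore $\Gamma\cap\Phi^\circ=\Phi^\circ$ as schemes.

Now let $\Gamma'\subset\Gamma$ be the open subscheme where $I'\in U_n$ and $I\in U_{n-1}$. By Lemma~\ref{nested}, we may identify $\hC$ with the closed subvariety of $U_n\times\bA^{2n}\times U_{n-1}$ defined by
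\[
I'\subset I,\qquad[I']=[I]+\sum_i[p_i].
\]
We have shown that the support of $\Gamma'$ is contained in $\hC$. The irreducible variety $\Phi^\circ$ dominates both $H_m$ and $H_{m+n}$, so it meets $\Gamma'$. The intersection is a smooth open subscheme of $\Gamma'$ of dimension $2(m+n)=n^2+n$. Since $\hC$ is irreducible of this dimension, $\Gamma'$ has support $\hC$ and is generically reduced. A generically reduced Cohen--Macaulay scheme is reduced, and so $\Gamma'=\hC$.

By \eqref{invariants}, $\oO(C)$ is a direct summand of $\oO(\hC)$, so $C$ is Cohen--Macaulay. It is smooth in codimension one by Lemma~\ref{dimension}, and therefore normal.
\end{proof}

\section{The Canonical Model and the Canonical Ring}\label{canonical}

In this section, we apply the cluster construction a second time, with
\[
m=n,\qquad S=\fg\times\fg,\qquad W=\hC .
\]
Since $C$ is normal and $C-C^\circ$ has codimension at least two, the canonical module of $C$ and its reflexive powers are
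\[
\omega_C^{[k]}=H^0(C^\circ,\omega_{C^\circ}^{\otimes k}),\qquad \omega_C=\omega_C^{[1]}.
\]

\subsection{A small Gorenstein modification}
Let $\tC\subset C\times H_n$ be the closure of the graph of $h$, with its reduced structure, and let $\pi\colon\tC\to C$ be the projection.

\begin{thm}\label{model} \emph{(Canonical model)}
We have $\tC=\Gamma(\hC)$. The variety $\tC$ is normal and Gorenstein with $\omega_{\tC}\cong\oO(1)$. The morphism $\pi$ is projective, $\omega_{\tC}$ is $\pi$-ample, and $\pi$ is an isomorphism over $C^\circ$. The complement of $\pi^{-1}(C^\circ)$ in $\tC$ has codimension at least two.
\end{thm}

\begin{proof}
By Proposition~\ref{CM}, $\hC$ is Cohen--Macaulay of dimension $n^2+n$. The scheme $\hC\times_{\bA^{2n}}\hH_n$ is finite over the set $F$ of Lemma~\ref{dimension}, so \eqref{hypothesis} holds. By Proposition~\ref{tool}, $\Gamma(\hC)$ is Cohen--Macaulay of pure dimension $n^2+n$. The ideal of $C$ is contained in $\iI_{\hC}$, so $\Gamma(\hC)$ is a closed subscheme of $C\times H_n$. It is supported in $F$.

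We next describe it over $C^\circ$. Since $h$ is smooth, the scheme $C^\circ\times_{H_n}\hH_n$ is reduced, and therefore equals the part of $\hC$ lying over $C^\circ$. Consider a morphism $T\to C^\circ\times H_n$. Let $I'$ be the family of ideals on $T$ induced through $h$, and let $I$ be the family induced by the second factor. Condition \eqref{functor} says that, as quotients of $\oO_T\otimes R_n$, the Procesi algebra of $I$ is a quotient of that of $I'$.

Taking $\fS_{n-1}$-invariants, we see that this implies $I'\subset I$. Both families have colength $n$, so $I'=I$. The converse is clear. Thus the part of $\Gamma(\hC)$ over $C^\circ$ is the graph of $h$, as a scheme.

By Lemma~\ref{dimension}, the complement of this smooth irreducible open subscheme has codimension at least two in $\Gamma(\hC)$. By Serre's criterion, $\Gamma(\hC)$ is integral and normal, and so it equals $\tC$. The reflexive sheaves $\omega_{\tC}$ and $\oO(1)$ are isomorphic over $C^\circ$ by Lemma~\ref{omega}, hence on all of $\tC$. As $\tC$ is Cohen--Macaulay, it is Gorenstein.

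Finally, $\tC$ is a closed subscheme of $C\times_{\bA^{2n}/\fS_n}H_n$. The remaining assertions follow from the corresponding properties of the Hilbert--Chow morphism.
\end{proof}

\subsection{Generators of the pluricanonical modules}
By Theorem~\ref{model}, we have
\[
\omega_C^{[k]}=H^0(\tC,\oO(k)),
\]
compatibly with products. Pulling back sections from $H_n$ gives maps $A^k\to\omega_C^{[k]}$. Let $\fm\subset\oO(C)$ be the ideal of the origin.

\begin{thm}\label{ring} \emph{(Canonical ring)}
For every $k\ge1$, the $\oO(C)$-module $\omega_C^{[k]}$ is generated by $A^k$, and the induced map
\begin{equation}\label{generators}
A^k/R_{n,+}^{\fS_n}A^k\longrightarrow\omega_C^{[k]}/\fm\,\omega_C^{[k]}
\end{equation}
is an isomorphism. In particular, the minimal number of generators of $\omega_C^{[k]}$ is $\frac1{kn+1}\binom{(k+1)n}n$. The $\oO(C)$-algebra $\bigoplus_{k\ge0}\omega_C^{[k]}$ is generated in degree one and its $\Proj$ is $\tC$.
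\end{thm}

\begin{proof}
Since $\tC=\Gamma(\hC)$, generation by $A^k$ is Proposition~\ref{tool}(2). As $A^k$ is spanned by products of elements of $A$, the canonical ring is generated in degree one. Its $\Proj$ is $\tC$ because $\oO(1)$ is $\pi$-ample.

The function $\sum_ix_i^ay_i^b$ on $H_n$ and the function $\tr(X^aY^b)$ on $C$ have the same pullback to $\tC$. Hence \eqref{generators} is well defined, and it is surjective by the above.

Suppose that $a\in A^k$ maps to zero. Then
\[
a=\sum_jc_ja_j\quad\text{in }H^0(\tC,\oO(k)),\qquad c_j\in\fm,\quad a_j\in A^k .
\]
The group $\GL_n$ acts on $\tC$ by conjugation on $C$ and trivially on $H_n$. The sections pulled back from $H_n$ are invariant. Applying the Reynolds operator, we may assume that the $c_j$ are invariant.

The restriction $\bar c_j$ of $c_j$ to the space $\bA^{2n}$ of diagonal pairs then lies in $R_{n,+}^{\fS_n}$. A diagonal pair with distinct joint eigenvalues $p=(p_1,\dots,p_n)$ is cyclic, and $h$ sends it to the ideal of these points. Evaluating our relation there gives $a(p)=\sum_j\bar c_j(p)a_j(p)$. Such $p$ are dense in $\bA^{2n}$, so $a\in R_{n,+}^{\fS_n}A^k$. Thus \eqref{generators} is injective.

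A homogeneous lift of a basis of the source of \eqref{generators} generates $A^k$ over $R_n^{\fS_n}$, and hence generates $\omega_C^{[k]}$ over $\oO(C)$. No smaller set can generate, and Theorem~\ref{haiman}(4) gives the number.
\end{proof}

\begin{rmk}
For $n=2$, the variety $C$ is the product of $\bA^2$ with the cone of $2\times3$ matrices of rank at most one. The modification $\tC$ replaces this cone with the total space of $\oO_{\mathbb{P}^1}(-1)^{\oplus3}$. The module $\omega_C^{[k]}$ has $k+1$ generators, in agreement with Theorem~\ref{ring}.
\end{rmk}

\section{Applications}\label{applications}

We now turn to the diagonal commutator scheme. We translate the case $k=1$ of Theorem~\ref{ring} into equations by the usual mechanism of linkage \cite{PS}, and then read off the end of the minimal free resolution of $\oO(C)$.

\subsection{Equations of the link}
Let $I_D\subset\oO(\fg\times\fg)$ be the ideal generated by the $n^2-n$ off-diagonal entries of $[X,Y]$. By \cite{Knu}, its zero scheme $D$ is a reduced complete intersection of dimension $n^2+n$, and $C$ is one of its components. Let $D'$ be the closure of $D-C$ and let $I_{D'}$ be its radical ideal.

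Let $\sigma\colon P\to\bC\langle X,Y\rangle$ be the symmetrization map. It sends $x^ay^b$ to the average of the words with $a$ letters $X$ and $b$ letters $Y$. Equivalently, it is the linear map with $\sigma((sx+ty)^d)=(sX+tY)^d$ for all $s,t\in\bC$ and $d\ge0$.

\begin{defi} \emph{(Diagonal determinants)}
We define a linear map $\delta\colon A\to\oO(\fg\times\fg)$ by
\[
\delta(f_1\wedge\dots\wedge f_n)=\det\big(\sigma(f_j)(X,Y)_{ii}\big)_{1\le i,j\le n}.
\]
\end{defi}

The map $\delta$ preserves bidegrees, and the restriction of $\delta(a)$ to diagonal pairs is $a$.

\begin{thm}\label{link}
We have $I_{D'}=I_D+(\delta(a)\ \vert\ a\in A)$. If homogeneous elements $a_1,\dots,a_r\in A$ give a basis of $A/R_{n,+}^{\fS_n}A$, then $\delta(a_1),\dots,\delta(a_r)$ form a minimal system of generators of $I_{D'}/I_D$. Their number is $\frac1{n+1}\binom{2n}n$, and their bidegrees, when the $a_j$ are bihomogeneous, are recorded by the $q,t$-Catalan polynomial $C_n^{(1)}(q,t)$.
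\end{thm}

\begin{proof}
We first show that $\delta(A)\subset I_{D'}$, by the trace argument of \cite{Knu}. For $(s,t)\ne(0,0)$, the matrix $[X,Y]$ is the commutator of $sX+tY$ with another matrix. Hence $\tr((sX+tY)^d[X,Y])=0$, and so
\[
\tr\big(\sigma(f)(X,Y)\,[X,Y]\big)=0\qquad\text{for all }f\in P.
\]
At a point of $D-C$, the commutator is a nonzero diagonal matrix. The diagonals of the matrices $\sigma(f)(X,Y)$ therefore lie in a common hyperplane, and every $\delta(a)$ vanishes.

Let $\fa=I_{D'}/I_D$ and let $\fa'\subset\fa$ be the graded submodule generated by $\delta(A)$. Since $D$ is reduced, $\fa$ is the annihilator of the ideal of $C$ in $\oO(D)$, and restriction to $C$ embeds $\fa$ as an ideal of $\oO(C)$. Since $D$ is a complete intersection of the same dimension as $C$,
\begin{equation}\label{linkage}
\fa=\Hom_{\oO(D)}(\oO(C),\oO(D))\cong\omega_C.
\end{equation}

On $C^\circ$, the bundle $h^*\bB$ is a subbundle of $\fg\otimes\oO$. Taking diagonal entries gives a map $h^*\bB\to\oO^{\oplus n}$. By Lemma~\ref{omega} and the normality of $C$, its determinant induces a homomorphism
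\[
\psi\colon\omega_C\longrightarrow\oO(C),\qquad\psi(a)=\delta(a)|_C\quad\text{for }a\in A.
\]
It is nonzero, and hence injective, because $\omega_C$ is torsion free of rank one. By Theorem~\ref{ring}, its image is $\fa'$.

Composing \eqref{linkage} with $\psi$, we get an endomorphism of $\fa$ with image $\fa'$. As $\oO(C)$ is a normal domain, this endomorphism is multiplication by some $u\in\oO(C)$. Thus $\fa'=u\fa$.

If the points $p=(p_1,\dots,p_n)$ are distinct, there is an $a\in A$ with $a(p)\ne0$. Since $u$ divides $\delta(a)|_C$, it does not vanish at the diagonal pair given by $p$. The restriction of $u$ to the diagonal pairs is therefore a polynomial on $\bA^{2n}$ whose zeros lie in a subset of codimension two. It must be a nonzero constant, and in particular $u(0)\ne0$.

The finitely generated graded module $\fa/\fa'$ is killed by $u$, so it vanishes at the origin and is zero. Hence $\fa=\fa'$, and $\psi$ is an isomorphism from $\omega_C$ onto $\fa$. The assertions on minimal generators follow from \eqref{generators} and Theorem~\ref{haiman}(4).
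\end{proof}

For example, when $n=3$ we have $C_3^{(1)}(q,t)=qt+q^3+q^2t+qt^2+t^3$. The five determinants may be taken with columns the diagonals of
\[
(1,X,Y),\quad(1,X,X^2),\quad(1,X^2,Y),\quad(1,X,Y^2),\quad(1,Y,Y^2).
\]

\begin{rmk}
For $n\ge4$, mixed monomials are needed even set-theoretically. Take a diagonal pair with distinct joint eigenvalues, the first four being $(0,0)$, $(1,0)$, $(0,1)$ and $(1,1)$. Some $\delta(a)$ is nonzero at this pair, so it does not lie on $D'$. However, the diagonals of all the powers $X^d$ and $Y^d$ are orthogonal to $(1,-1,-1,1,0,\dots,0)$.
\end{rmk}

\subsection{The last syzygies}
We give $\oO(\fg\times\fg)$ its standard grading. List the monomials of $P$ in order of increasing degree, and let $d_n$ be the sum of the degrees of the first $n$ of them. This is the least degree of a nonzero element of $A=\wedge^nP$.

\begin{cor}\label{betti}
Write $C_n^{(1)}(q,q)=\sum_dc_dq^d$. The last module in the minimal graded free resolution of $\oO(C)$ over $\oO(\fg\times\fg)$ lies in homological degree $n^2-n$ and equals
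\[
\bigoplus_d\oO(\fg\times\fg)\big(-(2n^2-2n-d)\big)^{\oplus c_d}.
\]
Hence the Cohen--Macaulay type of $C$ at the origin is $\frac1{n+1}\binom{2n}n$, and the Castelnuovo--Mumford regularity of $\oO(C)$ is $n^2-n-d_n$.
\end{cor}

\begin{proof}
The scheme $D$ is a complete intersection of $n^2-n$ quadrics in $2n^2$ variables, so its graded canonical module is $\oO(D)(-2n)$. The graded form of \eqref{linkage} is thus $\omega_C\cong\fa(-2n)$. By Theorem~\ref{link}, $\omega_C$ has $c_d$ minimal generators in degree $2n+d$.

By Proposition~\ref{CM}, $\oO(C)$ is Cohen--Macaulay of codimension $n^2-n$. Applying $\Hom(-,\oO(\fg\times\fg)(-2n^2))$ to its minimal resolution gives the minimal resolution of $\omega_C$. This proves the formula for the last module. The regularity of a Cohen--Macaulay quotient is attained at the last step of its resolution, where it equals $(2n^2-2n-d_n)-(n^2-n)$.
\end{proof}

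\end{document}
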